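\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem\rm}[section]
\newtheorem{lemma}[theorem]{\sc Lemma\rm}
\newtheorem{proposition}[theorem]{\sc Proposition\rm}
\def\RR{{\mathbb R}}
\def\Sphere{{\mathbb S}}
\def\eps{{\varepsilon}}
\def\mcA{{\mathcal A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Global minimality of $\RR^2$-valued and $\Sphere^2$-valued Ginzburg--Landau vortex solutions in the unit disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the functional
\[
E_{\eps,\eta}[m]=\int_{B^N}\Big[\frac12|\nabla m|^2+\frac1{2\eps^2}W(1-|m|^2)+\frac1{2\eta^2}\tilde W(m_{N+1}^2)\Big]dx
\]
with $m(x)=(x,0)$ on $\partial B^N$, together with its $\RR^N$-valued limit ($\eta=0$) and its $\Sphere^N$-valued limit ($\eps=0$). For $N=2$, all convex potentials $W,\tilde W$ and all values of the parameters, we prove that the radially symmetric vortex solutions are the only global minimizers in each of the three models. In particular, the magnetic vortex is the ground state of an easy-plane ferromagnetic disk with this boundary condition, for every strength of the anisotropy. For $N\geq3$ we prove the same among curl-free configurations, which settles the case $N=3$ left open by Ignat, Nahon and Nguyen. The main tool is a symmetrization of vector fields, based in the plane on the distance function of the metric $|u||dx|$.
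\end{abstract}

\tableofcontents

\section{Introduction}

Ignat and Nguyen \cite{IN1} proved that the degree-one vortex solutions of three Ginzburg--Landau type models in the unit ball $B^N\subset\RR^N$ are local minimizers, for general convex potentials. They left open whether these solutions are global minimizers when $2\leq N\leq6$. This has since been proved for the $\RR^N$-valued model with the standard quartic potential \cite{CLWY,IN2}. In this paper we answer the question in dimension $N=2$ for all three models and all admissible potentials.

Throughout, $r=|x|$, $n(x)=x/|x|$, and the potentials are those of \cite{IN1}:
\begin{equation}\label{Eq:W}
W\in C^2((-\infty,1]),\ \tilde W\in C^2([0,\infty))\ \text{ are non-negative and convex, }\ W(0)=\tilde W(0)=0.
\end{equation}
The first model is the Ginzburg--Landau (GL) functional
\[
E^{GL}_\eps[u]=\int_{B^N}\Big[\frac12|\nabla u|^2+\frac1{2\eps^2}W(1-|u|^2)\Big]dx
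\]
on $\mcA^{GL}=\{u\in H^1(B^N,\RR^N):u(x)=x\text{ on }\partial B^N\}$. Its vortex solution is the unique critical point of the form $u_\eps=f_\eps(r)n$. The second model comes from micromagnetics:
\[
E^{MM}_\eta[m]=\int_{B^N}\Big[\frac12|\nabla m|^2+\frac1{2\eta^2}\tilde W(m_{N+1}^2)\Big]dx
\]
on $\mcA^{MM}=\{m\in H^1(B^N,\Sphere^N):m(x)=(x,0)\text{ on }\partial B^N\}$. For $2\leq N\leq6$, the only dimensions in which we consider it, it has exactly one pair of escaping vortex solutions $m_\eta^\pm=(\tilde f_\eta(r)n,\pm g_\eta(r))$ with $g_\eta>0$.

\begin{theorem}\label{Thm:GL}
Let $N=2$ and assume \eqref{Eq:W}. For every $\eps>0$, $u_\eps$ is the unique minimizer of $E^{GL}_\eps$ in $\mcA^{GL}$.
\end{theorem}

\begin{theorem}\label{Thm:MM}
Let $N=2$ and assume \eqref{Eq:W}. For every $\eta>0$, the minimizers of $E^{MM}_\eta$ in $\mcA^{MM}$ are exactly $m_\eta^+$ and $m_\eta^-$.
\end{theorem}

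For $W(t)=t^2/2$, Theorem \ref{Thm:GL} is due to Pacard and Rivi\`ere \cite{PR} for small $\eps$ and to Chen, Liu, Wei and Yang \cite{CLWY} for all $\eps$. Ignat and Nguyen \cite{IN2} then treated this potential in every dimension. The proofs in \cite{CLWY,IN2} rely on the quartic form of the potential and on the minimality of the entire vortex, which in the plane goes back to Mironescu \cite{Mir2}. We use neither. For general convex $W$, global minimality for all $\eps$ was known when $N\geq7$ \cite{INSZ}; for stability in the disk see also \cite{LL1,Mir1}. In the setting of Theorem \ref{Thm:MM}, local minimality was proved by Hang and Lin \cite{HL} for $\tilde W(t)=t$ and in \cite{IN1} in general. To our knowledge, global minimality for all $\eta$ was open even for $\tilde W(t)=t$. Recent symmetry results for related energies, obtained by other methods, concern chiral skyrmions \cite{DMSS} and constraint maps \cite{DLLM}.

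The third model is the extended functional
\[
E_{\eps,\eta}[m]=\int_{B^N}\Big[\frac12|\nabla m|^2+\frac1{2\eps^2}W(1-|m|^2)+\frac1{2\eta^2}\tilde W(m_{N+1}^2)\Big]dx
\]
on $\mcA=\{m\in H^1(B^N,\RR^{N+1}):m(x)=(x,0)\text{ on }\partial B^N\}$. It always has the non-escaping critical point $\bar m_\eps=(u_\eps,0)$. Let $\ell(\eps)$ be the first Dirichlet eigenvalue of $-\Delta-\eps^{-2}W'(1-f_\eps^2)$ in $B^N$. By \cite{IN1}, escaping critical points $m^\pm_{\eps,\eta}=(f_{\eps,\eta}(r)n,\pm g_{\eps,\eta}(r))$ with $g_{\eps,\eta}>0$ exist if and only if
\begin{equation}\label{Eq:Esc}
\ell(\eps)+\eta^{-2}\tilde W'(0)<0,
\end{equation}
and there is then exactly one such pair.

\begin{theorem}\label{Thm:Ext}
Let $N=2$, assume \eqref{Eq:W}, and let $\eps,\eta>0$.
\begin{enumerate}[(a)]
\item If \eqref{Eq:Esc} holds, the minimizers of $E_{\eps,\eta}$ in $\mcA$ are exactly $m_{\eps,\eta}^+$ and $m_{\eps,\eta}^-$.
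\item Otherwise, $\bar m_\eps$ is the unique minimizer of $E_{\eps,\eta}$ in $\mcA$.
\end{enumerate}
\end{theorem}

Part (b) includes the bifurcation curve, on which the second variation at $\bar m_\eps$ is degenerate. The case without anisotropy, $\tilde W\equiv0$, was treated by Ignat and Rus \cite{IR}.

In higher dimensions our result is partial. We write $m=(u,\psi)$ with $u\in\RR^N$, and call $u$ the in-plane part. In each model, the in-plane part $U$ of the vortex solutions named above solves $-\Delta U=qU$ for a radial function $q$; see \eqref{Eq:q}. Let $\mu$ be the second eigenvalue of $-\Delta-q$ on radial functions in $B^N$ with the Neumann boundary condition.

\begin{theorem}\label{Thm:High}
Let $N\geq3$, with $N\leq6$ for the $\Sphere^N$-valued model, and assume \eqref{Eq:W}. The conclusions of Theorems \ref{Thm:GL}--\ref{Thm:Ext} hold
\begin{enumerate}[(a)]
\item for all $\eps,\eta>0$, among configurations whose in-plane part is curl-free;
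\item among all configurations, provided $\mu>0$.
\end{enumerate}
\end{theorem}

Ignat, Nahon and Nguyen \cite{INN} proved (a) for $N\geq4$ and expected it for $N\in\{2,3\}$. Theorems \ref{Thm:GL}--\ref{Thm:High} confirm this. The eigenfunction belonging to $\mu$ vanishes on an interior sphere, so $\mu$ exceeds the first Dirichlet eigenvalue of $-\Delta-q$. Hence (b) asks less than the non-negativity of $-\Delta-q$ on $H^1_0$, on which the method of \cite{INSZ} rests. We expect the conclusions to hold for $3\leq N\leq6$ with neither restriction, but we do not prove this.

Our proofs rest on a symmetrization. We write $B_R$ for the ball of radius $R$ centered at $0$, and $w^*$ for the symmetric decreasing rearrangement of $w\geq0$. For $c>0$, let $\mathcal X_c$ be the set of $u\in H^1_{loc}(\RR^N,\RR^N)$ which equal $(cr+c'r^{1-N})n$ outside some ball, for some $c'\in\RR$. With $|\curl u|^2=\sum_{i<j}(\partial_iu_j-\partial_ju_i)^2$, set
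\begin{gather}
h=\big((\dv u)^2+|\curl u|^2\big)^{1/2},\label{Eq:h}\\
k=\big((h-Nc)_+\big)^*,\qquad F(r)=cr+r^{1-N}\int_0^rk(s)s^{N-1}ds,\qquad u^\sharp=F(r)n.\label{Eq:F}
\end{gather}

\begin{theorem}\label{Thm:Sym}
Let $u\in\mathcal X_c$, and suppose that $N=2$ or that $\curl u=0$. Then
\[
\int_{\RR^N}|\nabla u^\sharp-cI|^2dx\leq\int_{\RR^N}|\nabla u-cI|^2dx,
\]
and for every $R>0$ there is a set $K\subset\RR^N$ with
\begin{equation}\label{Eq:Sym}
|K|=|B_R|\quad\text{and}\quad\int_K|u|^2dx\leq\int_{B_R}|u^\sharp|^2dx.
\end{equation}
\end{theorem}

Unlike the symmetrizations by spherical averages in \cite{LL1,INN}, this one has no prescribed center and needs no condition on spherical means. For $u=\nabla\varphi$, we take for $K$ a sublevel set of $\varphi$ and follow Talenti's argument \cite{Tal}. For a general planar field, we construct $\varphi$ with $|\nabla\varphi|=|u|$ whose flux out of each sublevel set is at most the integral of $h$ over that set. This $\varphi$ is a distance function for the metric $|u||dx|$. As in the work of Fiala \cite{Fiala} and Hartman \cite{Hartman} on geodesic circles, the Gauss--Bonnet formula controls the growth of its level lines. The Euler characteristic in that formula is then absorbed by the degree of $u$. To arrange this when $u$ has several zeros, we choose $\varphi$ by a duality argument inspired by the minimal connections of Brezis, Coron and Lieb \cite{BCL}.

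Section \ref{Sec:Prof} collects what we need about the radial profiles. Theorem \ref{Thm:Sym} is proved in Section \ref{Sec:Sym}, and Theorems \ref{Thm:GL}--\ref{Thm:High} in Section \ref{Sec:Min}.

\section{Vortex radial profiles}\label{Sec:Prof}

We use one notation for the three models. The pair $(f,g)$ stands for $(f_\eps,0)$ in the GL model and for $(\tilde f_\eta,g_\eta)$ in the $\Sphere^N$-valued model. In the extended model it stands for $(f_{\eps,\eta},g_{\eps,\eta})$ if \eqref{Eq:Esc} holds and for $(f_\eps,0)$ otherwise. Put
\begin{gather*}
U=fn,\qquad X=1-f^2-g^2,\qquad\beta=\eta^{-2}\tilde W'(g^2),\\
e=(f')^2+(g')^2+\frac{N-1}{r^2}f^2+\beta g^2,
\end{gather*}
with $\beta=0$ in the GL model, and
\begin{equation}\label{Eq:q}
q=\begin{cases}\eps^{-2}W'(X)&\text{in the GL and extended models,}\\ e&\text{in the $\Sphere^N$-valued model.}\end{cases}
\end{equation}
The following facts are contained in \cite[Theorems 2.1, 2.4, 2.6 and Lemma 2.3]{IN1}.
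\begin{itemize}
\item We have $f/r,g\in C^2([0,1])$, $g'(0)=0$, $f(1)=1$ and $g(1)=0$. In $(0,1)$ we have $f>0$, $f'>0$, $g\geq0$, $g'\leq0$, $X\geq0$ and
\begin{equation}\label{Eq:ODE}
f''+\frac{N-1}rf'-\frac{N-1}{r^2}f=-qf,\qquad g''+\frac{N-1}rg'=(\beta-q)g.
\end{equation}
\item In the extended model, $(U,\pm g)$ are the only minimizers among the maps in $\mcA$ of the form $(\hat f(r)n,\hat g(r))$.
\end{itemize}
In the extended and $\Sphere^N$-valued models we also have
\begin{equation}\label{Eq:T}
T[p]:=\int_{B^N}\big[|\nabla p|^2+(\beta-q)p^2\big]dx\geq0=T[g]\quad\text{for all }p\in H^1_0(B^N).
\end{equation}
Indeed, if $g>0$, then $g$ is a first eigenfunction by \eqref{Eq:ODE}. If $g\equiv0$, then \eqref{Eq:T} is the negation of \eqref{Eq:Esc}.

We need one further property.

\begin{lemma}\label{Lem:q}
In each model, $q$ is continuous, non-negative and non-increasing on $[0,1]$.
\end{lemma}

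\begin{proof}
By \eqref{Eq:W}, $W'(0)=0$, and $W'$, $\tilde W'$ are non-negative and non-decreasing on $[0,1]$. Thus $q\geq0$, $\beta\geq0$ and $\beta'\leq0$. Continuity is clear. From \eqref{Eq:ODE},
\[
e'=-\frac{2(N-1)}r\Big[\Big(f'-\frac fr\Big)^2+(g')^2\Big]+4\beta gg'+\beta'g^2+qX'\leq qX'.
\]
In the $\Sphere^N$-valued model $X\equiv0$ and $q=e$, so we are done.

In the other two models it suffices to show that $X$ is non-increasing. The inequality above says that $P=e-\eps^{-2}W(X)$ is non-increasing, and \eqref{Eq:ODE} gives
\begin{equation}\label{Eq:X}
-\frac12\Big(X''+\frac{N-1}rX'\Big)=e-q(1-X)=P+\eps^{-2}\big[W(X)-(1-X)W'(X)\big].
\end{equation}
Suppose that $X$ fails to be non-increasing. Since $X'(0)=0$ and $X\geq0=X(1)$, there are $0\leq r_1<r_2\leq1$ with $X'(r_1)=0$, $X(r_2)=X(r_1)$ and $X>X(r_1)$ in $(r_1,r_2)$. Multiply \eqref{Eq:X} by $X'$ and integrate over $(r_1,r_2)$. The terms containing $W$ integrate to zero, and we get
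\[
0>-\frac14X'(r_2)^2-\frac{N-1}2\int_{r_1}^{r_2}\frac{(X')^2}r\,dr=-\int_{r_1}^{r_2}P'\,\big(X-X(r_1)\big)dr\geq0,
\]
a contradiction.
\end{proof}

\section{Symmetrization of vector fields}\label{Sec:Sym}

\subsection{A comparison lemma for sublevel sets}

The next lemma is a variant of Talenti's argument \cite{Tal}. For the equality case we use the theorem of Brothers and Ziemer \cite{BZ}: if $w\in H^1(\RR^N)$ is non-negative with compact support, $\|\nabla w\|_{L^2}=\|\nabla w^*\|_{L^2}$, and $\nabla w^*\neq0$ a.e.\ in $\{w^*>0\}$, then $w$ is a translate of $w^*$.

\begin{lemma}\label{Lem:Tal}
Let $N\geq2$ and $c>0$. Let $h\geq0$ satisfy $(h-Nc)_+\in L^2(\RR^N)$, and define $F$ by \eqref{Eq:F}. Let $\varphi\in H^1_{loc}(\RR^N)$ have bounded sublevel sets $K_t=\{\varphi<t\}$, and suppose that
\begin{equation}\label{Eq:Flux}
\int_{\{s<\varphi<t\}}|\nabla\varphi|^2dx\leq(t-s)\int_{K_t}h\,dx\quad\text{for all }s<t.
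\end{equation}
Then for every $R>0$ there is a set $K$ with $|K|=|B_R|$ and
\[
\int_K|\nabla\varphi|^2dx\leq\int_{B_R}F^2dx.
\]
The inequality is strict unless $\nabla\varphi=(Fn)(\cdot-a)$ in $a+B_R$ for some $a\in\RR^N$.
\end{lemma}

\begin{proof}
Define $V(t)=|K_t|=|B_{r(t)}|$ and
\[
A(t)=\int_{K_t}|\nabla\varphi|^2dx,\qquad\Lambda(t)=\int_{B_{r(t)}}F^2dx.
\]
Recall that $\nabla\varphi=0$ a.e.\ on each level set of $\varphi$. By \eqref{Eq:Flux}, $A$ is locally Lipschitz. For a.e.\ $t$ with $r(t)>0$, writing $S=|\partial B_{r(t)}|$, we have
\begin{equation}\label{Eq:Two}
A'\leq\int_{K_t}h\,dx\leq\int_{B_{r(t)}}(Nc+k)\,dx=SF(r(t)),\qquad S^2\leq{\rm Per}(K_t)^2\leq A'V'.
\end{equation}
The first chain uses the Hardy--Littlewood inequality. The second uses the isoperimetric inequality, the coarea formula and the Cauchy--Schwarz inequality. Therefore
\[
A'\leq\frac{(A')^2V'}{S^2}\leq F(r(t))^2V'=\Lambda'.
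\]
Since $\Lambda$ is non-decreasing and $A(-\infty)=0$, it follows that $A\leq\Lambda$.

Choose $t$ with $|K_t|\leq|B_R|\leq|\{\varphi\leq t\}|$, and a set $K$ of measure $|B_R|$ between $K_t$ and $\{\varphi\leq t\}$. Then $\int_K|\nabla\varphi|^2=A(t)\leq\Lambda(t)\leq\int_{B_R}F^2$.

Suppose that equality holds. Since $F\geq cr>0$, we have $r(t)=R$. Moreover $\Lambda$ is absolutely continuous on $(-\infty,t]$, with $\Lambda'=A'$ a.e. Hence $r(\cdot)$ is continuous there, and locally absolutely continuous where it is positive. At a.e.\ level below $t$ with $r>0$, all the inequalities in \eqref{Eq:Two} are equalities. This gives $V'=S/F$, that is, $r'=1/F(r)$. The function $w=(t-\varphi)_+$ therefore has $w^*(x)=\int_{|x|}^RF(s)\,ds$ in $B_R$, and
\[
\int|\nabla w^*|^2dx=\int_{B_R}F^2dx=A(t)=\int|\nabla w|^2dx.
\]
By the Brothers--Ziemer theorem, $w=w^*(\cdot-a)$ for some $a$.
\end{proof}

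\subsection{A potential for planar vector fields}

\begin{lemma}\label{Lem:Pot}
Let $u\in C^\infty(\RR^2,\RR^2)$ equal $cx-y$ outside a compact set, where $c>0$ and $y\in\RR^2$. Suppose that $0$ is a regular value of $u$, and let $h$ be given by \eqref{Eq:h}. Then there is a locally Lipschitz function $\varphi$ with bounded sublevel sets which satisfies $|\nabla\varphi|=|u|$ a.e.\ and \eqref{Eq:Flux}.
\end{lemma}

\begin{proof}
The total degree of $u$ is one. Hence its zeros are finitely many points $a_0,\dots,a_J$ of index $+1$ and $b_1,\dots,b_J$ of index $-1$, for some $J\geq0$. Let $\rho=|u|$, and let $d(x,x')$ be the infimum of $\int_\gamma\rho\,ds$ over Lipschitz curves $\gamma$ joining $x$ to $x'$. For $\tau\in\RR^{J+1}$ put
\[
\varphi_\tau(x)=\min_{0\leq i\leq J}\big[\tau_i+d(a_i,x)\big],\qquad G(\tau)=\sum_{j=1}^J\varphi_\tau(b_j)-\frac J{J+1}\sum_{i=0}^J\tau_i.
\]
The function $G$ is continuous and is unchanged when the same constant is added to all the $\tau_i$. If $\min_i\tau_i=0$, the first sum is bounded independently of $\tau$. So $G$ attains its maximum. Fix a maximizer $\tau$ and let $\varphi=\varphi_\tau$. This function is locally Lipschitz and tends to $+\infty$ at infinity. Let $K_t=\{\varphi<t\}$.

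\medskip
\noindent\underline{Step 1:} {\it Each component $C$ of $K_t$ contains more points $a_i$ than points $b_j$.}

We first note that
\begin{equation}\label{Eq:Path}
\text{if }\tau_i+d(a_i,x)<t,\text{ then $a_i$ is joined to $x$ by a path in }K_t.
\end{equation}
Any curve from $a_i$ to $x$ with $\int_\gamma\rho\,ds<t-\tau_i$ will do. Let $J_+$ and $J_-$ be the numbers of points $a_i$ and $b_j$ in $C$. By \eqref{Eq:Path}, $J_+\geq1$, and $\tau_i+d(a_i,\cdot)\geq t$ in $C$ whenever $a_i\notin C$.

Now increase $\tau_i$ by a small $\delta>0$ for every $a_i\in C$. Then $\varphi_\tau(b_j)$ increases by $\delta$ if $b_j\in C$, and does not decrease otherwise. By the maximality of $\tau$, $J_-\leq\frac J{J+1}J_+<J_+$.

Let $\mathcal N(t)$ be the number of components of $K_t$, and $\deg(t)$ the sum of the indices of the zeros of $u$ in $K_t$. We have shown that
\begin{equation}\label{Eq:Deg}
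\mathcal N(t)\leq\deg(t)\quad\text{for all }t.
\end{equation}

\noindent\underline{Step 2:} {\it $|\nabla\varphi|=\rho$ at every point of differentiability with $\rho>0$, and $D^2\varphi\leq C_0I$ in the sense of distributions for some $C_0>0$.}

The bound $|\varphi(x)-\varphi(x')|\leq d(x,x')$ gives $|\nabla\varphi|\leq\rho$. If $\rho(x)>0$ and $\delta$ is small, every curve from a point $a_i$ to $x$ crosses $x+\partial B_\delta$. Hence
\[
\varphi(x)\geq\min_{x+\partial B_\delta}\varphi+\delta\min_{x+\bar B_\delta}\rho,
\]
which gives $|\nabla\varphi(x)|\geq\rho(x)$.

For the second claim we use the formula
\[
d(a_i,x)=\inf\Big\{\frac12\int_0^L\big[|\gamma'|^2+\rho(\gamma)^2\big]ds:\ L\geq1,\ \gamma(0)=a_i,\ \gamma(L)=x\Big\}.
\]
Here ``$\leq$'' is the arithmetic--geometric mean inequality. For ``$\geq$'', run along a given curve with speed $(\rho^2+\delta^2)^{1/2}$ and let $\delta\to0$. The condition $L\geq1$ costs nothing, because the curve may first rest at $a_i$, where $\rho=0$.

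Given $\gamma$ and $z\in\RR^2$, consider the curves $\gamma(s)\pm(s-L+1)_+z$. Since $D^2(\rho^2)$ is bounded on $\RR^2$, they yield
\[
d(a_i,x+z)+d(a_i,x-z)-2d(a_i,x)\leq C_0|z|^2.
\]
Thus each $d(a_i,\cdot)-C_0|x|^2/2$ is concave, and so is $\varphi-C_0|x|^2/2$.

\medskip
For the rest of the proof, fix $s<t$ and let $\zeta(\sigma)=\min\{(t-\sigma)_+,t-s\}$. Write $\nu=\nabla\varphi/\rho$, which is a unit vector a.e., and $(z_1,z_2)^\perp=(-z_2,z_1)$.

\medskip
\noindent\underline{Step 3:} {\it We prove that}
\begin{equation}\label{Eq:GB}
\int_{\{s<\varphi<t\}}|\nabla\varphi|^2dx\leq\int_{\RR^2}\zeta(\varphi)\,\nu\cdot\nabla\rho\,dx+2\pi\int_\RR\zeta(\sigma)\mathcal N(\sigma)\,d\sigma.
\end{equation}

Let $\varphi_\delta$ be the standard mollification of $\varphi$, so that $D^2\varphi_\delta\leq C_0I$. The functions $\zeta(\varphi_\delta)$ are supported in a fixed ball and converge to $\zeta(\varphi)$ uniformly and weakly in $H^1$. Also $\nabla\varphi_\delta\to\nabla\varphi$ in $L^2_{loc}$. Integrating by parts, we obtain
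\begin{equation}\label{Eq:Lap}
\int_{\{s<\varphi<t\}}|\nabla\varphi|^2dx=\lim_{\delta\to0}\int_{\RR^2}\zeta(\varphi_\delta)\Big[D^2\varphi_\delta(\nu_\delta,\nu_\delta)+D^2\varphi_\delta(\nu_\delta^\perp,\nu_\delta^\perp)\Big]dx,
\end{equation}
where $\nu_\delta=\nabla\varphi_\delta/|\nabla\varphi_\delta|$, and $\nu_\delta=(1,0)$ at critical points. We estimate the two terms separately.

\smallskip
\noindent{\it The normal term.} By Alexandrov's theorem (see \cite[Theorem 14.25]{Villani}), for a.e.\ $x$ there is a matrix $H(x)$ such that
\[
\nabla\varphi(x')=\nabla\varphi(x)+H(x)(x'-x)+o(|x'-x|)
\]
as $x'\to x$ through points of differentiability. At such $x$ we have $\nabla\varphi_\delta(x)\to\nabla\varphi(x)$ and $D^2\varphi_\delta(x)\to H(x)$. If also $\rho(x)>0$, the identity $|\nabla\varphi|=\rho$ gives $H\nu\cdot\nu=\nu\cdot\nabla\rho$ at $x$. The integrands are bounded above, so Fatou's lemma gives
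\begin{equation}\label{Eq:Nor}
\limsup_{\delta\to0}\int\zeta(\varphi_\delta)D^2\varphi_\delta(\nu_\delta,\nu_\delta)\,dx\leq\int\zeta(\varphi)\,\nu\cdot\nabla\rho\,dx.
\end{equation}

\noindent{\it The tangential term.} Call a component of a set $\{\varphi_\delta<\sigma\}$ \emph{essential} if it contains some $a_i$. Let $\mathcal N_\delta(\sigma)\leq J+1$ be the number of essential components. Let $\Omega_\delta$ be the open set of points $x$ with $\nabla\varphi_\delta(x)\neq0$ that lie on the boundary of an essential component of $\{\varphi_\delta<\varphi_\delta(x)\}$.

On $\Omega_\delta$ we have $D^2\varphi_\delta(\nu_\delta^\perp,\nu_\delta^\perp)=|\nabla\varphi_\delta|\kappa$, where $\kappa=\dv\nu_\delta$ is the curvature of the level line. If $\sigma$ is a regular value, each component $C$ of $\{\varphi_\delta<\sigma\}$ is a smooth bounded planar domain, and the Gauss--Bonnet formula gives $\int_{\partial C}\kappa=2\pi\chi(C)\leq2\pi$. By Sard's theorem and the coarea formula,
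\begin{equation}\label{Eq:Tan}
\int\zeta(\varphi_\delta)D^2\varphi_\delta(\nu_\delta^\perp,\nu_\delta^\perp)\,dx\leq2\pi\int_\RR\zeta\,\mathcal N_\delta\,d\sigma+C_0\int_{\RR^2\setminus\Omega_\delta}\zeta(\varphi_\delta)\,dx.
\end{equation}

Let $\sigma\notin\{\varphi(a_0),\dots,\varphi(a_J)\}$. For small $\delta$, the sets $\{\varphi_\delta<\sigma\}$ and $K_\sigma$ contain the same points $a_i$. Two of these points in the same component of $K_\sigma$ are joined by a compact path in $K_\sigma$, and this path lies in $\{\varphi_\delta<\sigma\}$ for small $\delta$. Hence $\limsup_{\delta\to0}\mathcal N_\delta(\sigma)\leq\mathcal N(\sigma)$.

Next we show that a.e.\ $x$ belongs to $\Omega_\delta$ for all small $\delta$. Let $\varphi$ be differentiable at $x$, with $\rho(x)>0$. By semiconcavity, $\nabla\varphi(x')\to\nabla\varphi(x)$ as $x'\to x$. So there is a ball around $x$ in which $\nu(x)\cdot\nabla\varphi_\delta\geq\rho(x)/2$ for all small $\delta$. Fix $x'=x-\theta\nu(x)$ in this ball, with $\theta>0$. Then $\varphi_\delta<\varphi_\delta(x)$ on the segment $(x,x']$, and $\varphi(x')<\varphi(x)$. By \eqref{Eq:Path}, $x'$ is joined to some $a_i$ by a compact path in $\{\varphi<\varphi(x)\}$. For small $\delta$ this path lies in $\{\varphi_\delta<\varphi_\delta(x)\}$, and so $x\in\Omega_\delta$.

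By dominated convergence, the last term in \eqref{Eq:Tan} tends to zero. By Fatou's lemma, the upper limit of the preceding term is at most $2\pi\int\zeta\mathcal N\,d\sigma$. Together with \eqref{Eq:Lap} and \eqref{Eq:Nor}, this proves \eqref{Eq:GB}.

\medskip
\noindent\underline{Step 4:} {\it Conclusion.}

The phase gradient $j=(u_1\nabla u_2-u_2\nabla u_1)/\rho^2$ is locally integrable, and
\[
\partial_1j_2-\partial_2j_1=2\pi\Big(\sum_i\delta_{a_i}-\sum_l\delta_{b_l}\Big).
\]
We test this identity with the compactly supported Lipschitz function $\int_{\varphi(x)}^\infty\zeta(\sigma)\,d\sigma$, whose gradient is $-\zeta(\varphi)\rho\nu$. This gives
\[
2\pi\int_\RR\zeta(\sigma)\deg(\sigma)\,d\sigma=\int_{\RR^2}\zeta(\varphi)\,\rho\,\nu^\perp\cdot j\,dx=-\int_{\RR^2}\zeta(\varphi)\,\rho\,\nu\cdot j^\perp dx.
\]
By \eqref{Eq:Deg} and \eqref{Eq:GB},
\[
\int_{\{s<\varphi<t\}}|\nabla\varphi|^2dx\leq\int_{\RR^2}\zeta(\varphi)\,\nu\cdot(\nabla\rho-\rho j^\perp)\,dx.
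\]
Away from the zeros, write locally $u=\rho e^{i\vartheta}$ in complex notation, so that $j=\nabla\vartheta$. Then
\[
h=|(\partial_1-i\partial_2)u|=|(\partial_1\rho+\rho j_2)-i(\partial_2\rho-\rho j_1)|=|\nabla\rho-\rho j^\perp|.
\]
Since $0\leq\zeta(\varphi)\leq(t-s)1_{K_t}$, we obtain \eqref{Eq:Flux}.
\end{proof}

\subsection{The symmetrization inequality}

\begin{proof}[Proof of Theorem \ref{Thm:Sym}]
For $v\in C_c^\infty(\RR^N,\RR^N)$ we have $\int|\nabla v|^2=\int(\dv v)^2+|\curl v|^2$. By cutting off and mollifying, this extends to $v=u-cx$, which is $O(r^{1-N})$ at infinity. Hence
\begin{equation}\label{Eq:Dir}
\int_{\RR^N}|\nabla u-cI|^2dx=\int_{\RR^N}\big[(h-Nc)^2+2Nc\,(h-\dv u)\big]dx\geq\int_{\RR^N}k^2dx.
\end{equation}
Equality holds if and only if $\curl u=0$ and $\dv u\geq Nc$ a.e. The field $u^\sharp-cx$ is the gradient of the Newtonian potential of $k$, so the right-hand side equals $\int|\nabla u^\sharp-cI|^2$. It remains to prove \eqref{Eq:Sym}.

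\medskip
\noindent\underline{Case 1:} $\curl u=0$. Then $u=\nabla\varphi$, where $\varphi\in H^2_{loc}$ has bounded sublevel sets, and $h=|\Delta\varphi|$. With $\zeta$ as above, the left-hand side of \eqref{Eq:Flux} equals $\int\zeta(\varphi)\Delta\varphi$. So \eqref{Eq:Flux} holds and Lemma \ref{Lem:Tal} applies.

\medskip
\noindent\underline{Case 2:} $N=2$. Cut off and mollify $u-cx$, and then subtract a small regular value. This gives maps $u^{(i)}$ as in Lemma \ref{Lem:Pot} such that $\nabla u^{(i)}-\nabla u\to0$ in $L^2(\RR^2)$, $u^{(i)}\to u$ in $L^2_{loc}$, and $|u^{(i)}|\geq c|x|-C$ outside a fixed ball. Rearrangement is a contraction in $L^2$, so the corresponding functions in \eqref{Eq:F} satisfy $k^{(i)}\to k$ in $L^2$ and $F^{(i)}\to F$ uniformly.

Let $M[v]$ be the minimum of $\int_K|v|^2$ over sets of measure $|B_R|$. It is attained on a set lying between $\{|v|<\lambda\}$ and $\{|v|\leq\lambda\}$ for some $\lambda$. Lemmas \ref{Lem:Tal} and \ref{Lem:Pot} give $M[u^{(i)}]\leq\int_{B_R}(F^{(i)})^2$. The $u^{(i)}$ are bounded in $L^2(B_{2R})$, so the levels $\lambda$ stay bounded and the minimizing sets stay in a fixed ball. Therefore $M[u]\leq\liminf_iM[u^{(i)}]\leq\int_{B_R}F^2$.
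\end{proof}

\section{Global minimality of vortex solutions}\label{Sec:Min}

\subsection{An inequality for the in-plane part}

We keep the notation of Section \ref{Sec:Prof}. For $u\in\mcA^{GL}$, let $D=(1-|u|^2)_+$, extended by zero outside $B^N$, and set
\[
\mathcal D[u]=\int_{B^N}\big[|\nabla u|^2-|\nabla U|^2\big]dx+\int_{B^N}q\,\big[D^*-(1-f^2)\big]dx.
\]

\begin{proposition}\label{Prop:Key}
Let $u\in\mcA^{GL}$. Suppose that $N=2$, or that $\curl u=0$, or that $\mu>0$. Then $\mathcal D[u]\geq0$, and $\mathcal D[u]=0$ only if $u=U$.
\end{proposition}

\begin{proof}
For $r>1$ set
\[
q(r)=0,\qquad f(r)=cr+(1-c)r^{1-N},\qquad\text{where }c=\frac{f'(1)+N-1}N>0.
\]
Then $f$ is $C^1$ and non-decreasing, $f\geq1$ for $r\geq1$, and $-\Delta U=qU$ in $\RR^N$. By Lemma \ref{Lem:q}, $q$ is non-increasing on $[0,\infty)$. The function $k_0=\dv U-Nc$ satisfies
\begin{equation}\label{Eq:k0}
k_0(r)=\int_r^\infty qf\,ds\geq0.
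\end{equation}
In particular $f\geq cr$.

Extend $u$ by $U$ outside $B^N$. Then $u\in\mathcal X_c$, the extension is curl-free if $u$ is, and $D=(1-|u|^2)_+$ on $\RR^N$. Since $\int\dv(u-U)=0$,
\begin{equation}\label{Eq:Dplane}
\mathcal D[u]=\int_{\RR^N}\big[|\nabla u-cI|^2-|\nabla U-cI|^2\big]dx+\int_{B^N}q\,\big[D^*-(1-f^2)\big]dx.
\end{equation}

\medskip
\noindent\underline{Case 1:} $N=2$ {\it or} $\curl u=0$.

\smallskip
\noindent{\it The inequality.} With $K$ as in \eqref{Eq:Sym}, the Hardy--Littlewood inequality gives
\begin{equation}\label{Eq:Conc}
\int_{B_R}D^*dx\geq\int_K(1-|u|^2)\,dx\geq\int_{B_R}(1-F^2)\,dx\quad\text{for every }R>0.
\end{equation}
The sets $\{q>s\}$ are centered balls. Integrating \eqref{Eq:Conc} over $s>0$, we get $\int qD^*\geq\int q(1-F^2)$. Together with \eqref{Eq:Dir} and $\int|\nabla U-cI|^2=\int k_0^2$, this yields
\[
\mathcal D[u]\geq\int_{\RR^N\setminus B^N}k^2dx+\int_{B^N}\big[k^2-k_0^2-q(F^2-f^2)\big]dx.
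\]
Write $F-f=z=fw$, so that $k-k_0=\dv(zn)$. The Cauchy--Schwarz inequality gives $z=o(r^{1-N/2})$ as $r\to0$, so no boundary terms arise at the origin below. By \eqref{Eq:k0}, $\int_{B^N}k_0\dv(zn)=\int_{B^N}qfz$. Hence the terms linear in $z$ cancel.

For the quadratic terms we use a Hardy decomposition, as in \cite{INSZ,IN1}. We have $\dv(zn)=fw'+w\dv U$, $(\dv U)'=-qf$, and $\dv U=Nc$ at $r=1$. An integration by parts gives
\[
\int_0^1\big[(\dv(zn))^2-qz^2\big]r^{N-1}dr=\int_0^1f^2(w')^2r^{N-1}dr+Nc\,w(1)^2.
\]
Therefore
\begin{equation}\label{Eq:Low}
\mathcal D[u]\geq\int_{\RR^N\setminus B^N}k^2dx+|\Sphere^{N-1}|\Big(\int_0^1f^2(w')^2r^{N-1}dr+Nc\,w(1)^2\Big)\geq0.
\end{equation}

\noindent{\it The equality case.} Suppose that $\mathcal D[u]=0$. By \eqref{Eq:Low}, $k=k_0$ and $F=f$. Equality holds in \eqref{Eq:Dir}, so $\curl u=0$ and $\int(\dv u-Nc)^2=\int k_0^2$. If $q\equiv0$, then $k_0=0$. In that case $u-U$ has zero divergence, zero curl and compact support, and so it vanishes.

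Otherwise, let $R_0\in(0,1]$ be the radius of the ball $\{q>0\}$. The two ends of \eqref{Eq:Conc} are equal when $B_R=\{q>s\}$, for a.e.\ $s\in(0,q(0))$. Letting $s\to0$, we see that they are equal for $R=R_0$. Now write $u=\nabla\varphi$, and take for $K$ the set that Lemma \ref{Lem:Tal} provides for this $\varphi$ and $R=R_0$. The inequality in that lemma must be an equality, so $u=U(\cdot-a)$ in some ball $a+B_{R_0}$.

By \eqref{Eq:k0}, $k_0=0$ for $r\geq R_0$. The ball $a+B_{R_0}$ thus carries all of $\int(\dv u-Nc)^2$, and $\dv u=Nc$ outside it. Consequently $u-U(\cdot-a)$ has zero divergence and zero curl in $\RR^N$. It is harmonic and vanishes on a ball, so it vanishes identically. Its limit at infinity is $ca$, so $a=0$ and $u=U$.

\medskip
\noindent\underline{Case 2:} $\mu>0$.

We use the center-of-mass argument of Weinberger \cite{Wein}. Let $\phi>0$ be the first Neumann eigenfunction of $-\Delta-q$ in $B^N$, which is radial. The continuous map $a\mapsto\int_{B^N}\phi(x)u(x+a)\,dx$ equals $ca\int_{B^N}\phi+o(1)$ as $|a|\to\infty$. By Brouwer's theorem it has a zero $a$.

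Let $v=u(\cdot+a)-U$. Then $v$ is bounded at infinity, $\nabla v\in L^2$, and $\int_{B^N}\phi v=0$. The Hardy--Littlewood inequality gives $\int qD^*\geq\int q(1-|U+v|^2)$. Since $\nabla U-cI=O(r^{-N})$, we also have $\int(\nabla U-cI):\nabla v=\int qU\cdot v$. So \eqref{Eq:Dplane} yields
\[
\mathcal D[u]\geq\int_{\RR^N}|\nabla v|^2dx-\int_{B^N}q|v|^2dx.
\]
Write $v=\bar v(r)+v^\circ$, where $\bar v$ is the spherical mean. The quadratic form splits accordingly, and $\bar v$ is orthogonal to $\phi$. For $v^\circ$ we use the Hardy decomposition with the factor $f$ and the Poincar\'e inequality on $\Sphere^{N-1}$, first for functions vanishing near $0$ and then by density and Fatou's lemma. We obtain
\[
\mathcal D[u]\geq\int_{\RR^N\setminus B^N}|\nabla v|^2dx+\int_{B^N}\Big[\mu|\bar v|^2+f^2\Big|\partial_r\frac{v^\circ}f\Big|^2\Big]dx+f'(1)\int_{\partial B^N}|v^\circ|^2dS\geq0.
\]
If $\mathcal D[u]=0$, then $v$ is constant outside $B^N$, so $v^\circ=0$ on $\partial B^N$. It follows that $v^\circ=\bar v=0$ in $B^N$. Thus $v\equiv0$, and as before $a=0$ and $u=U$.
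\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{Thm:GL}--\ref{Thm:High}]
Let $m=(u,\psi)$ be a competitor of finite energy, with $\psi=0$ in the GL model. Under the hypotheses of any of the four theorems, Proposition \ref{Prop:Key} applies to $u$. Let $p=|\psi|^*\in H^1_0(B^N)$. By the P\'olya--Szeg\H o inequality, equimeasurability and the convexity of $\tilde W$,
\begin{equation}\label{Eq:psi}
\int_{B^N}\Big[|\nabla\psi|^2+\frac{\tilde W(\psi^2)}{\eta^2}\Big]dx-\int_{B^N}\Big[|\nabla g|^2+\frac{\tilde W(g^2)}{\eta^2}\Big]dx\geq T[p]+\int_{B^N}q(p^2-g^2)\,dx,
\end{equation}
where we also used $T[g]=0$.

\medskip
\noindent\underline{The extended model.} Let $W_+(t)=W(t_+)$ for $t\leq1$, continued affinely as a $C^1$ function for $t>1$. It is convex and non-negative, $W_+(0)=0$, and $W(1-|m|^2)\geq W_+(D-\psi^2)$. For any such function, rearrangement does not increase the integral of $W_+$ applied to the difference of two non-negative functions \cite[Theorem 3.5]{LL2}. Hence
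\[
\int_{B^N}W(1-|m|^2)\,dx\geq\int_{B^N}W_+(D^*-p^2)\,dx.
\]
Bounding $W_+$ from below by its tangent at $X=1-f^2-g^2$, we get
\begin{equation}\label{Eq:pot}
\frac1{\eps^2}\int_{B^N}\big[W(1-|m|^2)-W(X)\big]dx\geq\int_{B^N}q\big[D^*-(1-f^2)\big]dx-\int_{B^N}q(p^2-g^2)\,dx.
\end{equation}
We add \eqref{Eq:psi} and \eqref{Eq:pot}. By Proposition \ref{Prop:Key} and \eqref{Eq:T},
\[
2\big(E_{\eps,\eta}[m]-E_{\eps,\eta}[(U,g)]\big)\geq\mathcal D[u]+T[p]\geq0.
\]
So $(U,\pm g)$ are minimizers.

If $m$ is a minimizer, then $\mathcal D[u]=0$ and so $u=U$. The convexity of $W$ and $\tilde W$, now without rearrangement, gives
\[
0=2\big(E_{\eps,\eta}[(U,\psi)]-E_{\eps,\eta}[(U,g)]\big)\geq T[\psi].
\]
By \eqref{Eq:T}, $\psi$ is either zero or a first Dirichlet eigenfunction of $-\Delta+\beta-q$. In both cases it is radial. The classification of radial minimizers recalled in Section \ref{Sec:Prof} then gives $\psi=\pm g$.

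\medskip
\noindent\underline{The $\RR^N$-valued GL model.} Inequality \eqref{Eq:pot} with $\psi=p=g=0$ gives
\[
2\big(E^{GL}_\eps[u]-E^{GL}_\eps[u_\eps]\big)\geq\mathcal D[u].
\]
By Proposition \ref{Prop:Key}, the right-hand side is positive unless $u=u_\eps$.

\medskip
\noindent\underline{The $\Sphere^N$-valued GL model.} Here $D=\psi^2$, so $D^*=p^2$, and $1-f^2=g^2$. Therefore \eqref{Eq:psi} gives
\[
2\big(E^{MM}_\eta[m]-E^{MM}_\eta[m_\eta^+]\big)\geq\mathcal D[u]+T[p]\geq0.
\]
If equality holds, then $u=U$ and so $|\psi|=g$. Since $g>0$ in $B^N$, the function $\psi/g$ belongs to $H^1_{loc}(B^N)$ and takes only the values $\pm1$. It is therefore constant, and $m=m_\eta^\pm$.
\end{proof}

\end{document}
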